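\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\dv}{\operatorname{div}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\numberwithin{equation}{section}

\title[Tensors along entire curves]{Holomorphic tensors along entire solutions of algebraic differential equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f$ be an entire curve in a projective variety of arbitrary dimension. Assume that $f$ is differentially algebraic, for instance tangent to a foliation by curves with arbitrary singularities. Assume also that the area of its discs is bounded by a polynomial in their boundary length. We show that the closure of $f(\C)$ contains an entire curve whose Zariski closure has a desingularisation $Y$ with the following property: every line bundle $L\subset\otimes^mT_Y^\star$ satisfies $\kappa(L)\le0$. In particular $\kappa(Y)\le 0$. The isoperimetric hypothesis holds for every entire curve in a projective manifold with $\pi_2=0$ and polynomial Dehn function. On such manifolds we thus obtain Lang's hyperbolicity conjecture for differentially algebraic curves. The main tool is an asymptotic residue formula, which we prove using the spectral gap $1/4$ of the hyperbolic plane.
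\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a subvariety of a complex projective space $\PP$, and let $f:\C\to X$ be an entire curve, that is, a non-constant holomorphic map. Homogeneous coordinates $(X_i)$ are \emph{adapted} to $f$ if $x=X_1/X_0$ is defined and non-constant along $f$. We denote by $K_f$ the field of meromorphic functions generated by the affine coordinates of $f$ and their iterated derivatives under $D=d/dx$. It does not depend on the coordinates.

We call $f$ \emph{differentially algebraic} if $K_f$ has finite transcendence degree over $\C$. This holds if $f$, or one of its lifts to a space of jets, is tangent to an algebraic foliation by curves and is not contained in the singular set. It imposes nothing on the parametrisation or the growth of $f$.

According to Green--Griffiths \cite{GG} and Lang \cite{Lang}, the Zariski closure of an entire curve should never be of general type. In particular, a variety all of whose subvarieties are of general type should contain no entire curve. Campana and P\u aun \cite{CP} proved that a projective manifold is of general type as soon as a tensor power of its cotangent bundle contains a big line bundle. So the problem is to bound the positivity of such line bundles in the presence of an entire curve.

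\smallskip
The difficulty is already visible for a foliation by curves $\mathcal F$ on a manifold $Z$. We have
$$K_Z=K_{\mathcal F}\otimes\det N^\star_{\mathcal F},$$
and the second factor has a connection along the leaves, due to Bott. Its degree on a compact leaf which avoids the singular set is therefore zero. On an entire leaf we must introduce a cut-off function $\chi$, and Stokes' formula leaves the term
\begin{equation}\label{flux}
\int_\C d\chi\wedge f^\star\theta ,
\end{equation}
where $\theta$ is the connection form. This form is unbounded near the singular set of $\mathcal F$.

For surfaces, McQuillan \cite{McQ} overcame the difficulty by means of Seidenberg's reduction of singularities; see also \cite{Bru}. The Green--Griffiths--Lang conjecture for surfaces has recently been settled in \cite{Surf}, and a sharp second main theorem appears in \cite{SMT}. In higher dimension, extensions of McQuillan's theorem such as \cite{Deng} impose conditions on the singularities of $\mathcal F$.

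\smallskip
Here we allow any dimension and any singularities, and we estimate \eqref{flux} through the conformal geometry of the curve. Let $|f'|$ be the Fubini--Study norm of the derivative. We say that $f$ satisfies a \emph{polynomial isoperimetric inequality} if there are $C,k\ge1$ such that
\begin{equation}\label{PI}
\int_U|f'|^2\le C\Big(1+\int_{\partial U}|f'|\Big)^k
\end{equation}
for all bounded Jordan domains $U\subset\C$ with piecewise smooth boundary.

A \emph{limit} of $f$ is an entire curve which is a locally uniform limit of maps $\zeta\mapsto f(z_j+r_j\zeta)$. A differentially algebraic curve $f$ is \emph{minimal} if $K_g$ and $K_f$ have the same transcendence degree for every limit $g$ of $f$. Minimal limits always exist (Lemma \ref{minimal}). Finally, a divisor on $\C$ is \emph{moderate} if its absolute value is bounded by a finite sum of divisors $|\dv h|$ and $|\dv dh|$, with $h\in K_f\setminus\C$.

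\begin{theo}\label{A}
Let $f$ be a minimal differentially algebraic entire curve which satisfies \eqref{PI} and is not contained in an algebraic curve. There are compactly supported functions $\chi_j:\C\to[0,1]$ and numbers $V_j>0$ such that the averages
$$\langle E\rangle_j=V_j^{-1}\sum_{z\in\C}\chi_j(z)E(z)$$
of divisors $E$ on $\C$ have the following properties as $j\to\infty$.
\begin{enumerate}
\item[(i)] If $h\in K_f\setminus\C$, then the average of the polar divisor of $h$ stays between two positive constants, and $\langle\dv dh\rangle_j\to0$.
\item[(ii)] If $W\not\equiv0$ is a meromorphic function with moderate divisor and $dW/W\in K_f\,dx$, then $\langle\dv W\rangle_j\to0$.
\end{enumerate}
\end{theo}

The function $W$ in (ii) need not belong to $K_f$, and we assume nothing about its growth. Applying the theorem to Wronskians of holomorphic tensors gives our main result.

\begin{theo}\label{B}
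Let $f:\C\to X$ be a differentially algebraic entire curve satisfying \eqref{PI}. Let $Y$ be a desingularisation of the Zariski closure of a minimal limit of $f$. If a line bundle $L$ has a non-zero morphism to $\otimes^mT_Y^\star$ for some $m\ge1$, then $\kappa(L)\le0$. In particular $\kappa(Y)\le0$, and $Y$ is special in the sense of \cite{Cam}.
\end{theo}

The inequality \eqref{PI} can be guaranteed by topology alone.

\begin{cor}\label{cor}
Let $X$ be a projective manifold such that $\pi_2(X)=0$ and the Dehn function of $\pi_1(X)$ is bounded by a polynomial. If all positive-dimensional subvarieties of $X$ are of general type, then $X$ contains no differentially algebraic entire curve.
\end{cor}

These results fall short of the conjectures above in three respects. The curve must be differentially algebraic, it must satisfy \eqref{PI}, and the conclusion concerns a limit of the curve. The last restriction does not matter for the question of hyperbolicity.

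\smallskip
In Section 2 we attach to $f$ a conformal metric of bounded geometry. By minimality, the form $\theta$ can be large only where this metric resembles that of a hyperbolic surface, and \eqref{PI} forces that surface to have no short essential loops. In Section 3 we deduce that $\theta$ is bounded in $L^p$ on average for every $p<1$. This is enough to make \eqref{flux} negligible on balls of polynomial area. Section 4 treats the points at which the curve passes through a singularity of the equation.

\section{Rescaling limits and the intrinsic metric}

Fix coordinates adapted to $f$. Let $\mathcal R$ be the polynomial ring in $x$ and the symbols $D^i(X_a/X_0)$, where $a\ge2$ and $i\ge0$. Let $I_f\subset\mathcal R$ be the prime ideal of relations satisfied by $f$. Then $K_f$ is the fraction field of $\mathcal R/I_f$.

\begin{lem}\label{minimal}
Let $f$ be differentially algebraic. Then $K_f$ is finitely generated, and $f$ has a minimal limit. If $f$ is minimal, then every limit $g$ of $f$ is minimal and $I_g=I_f$. The inequality \eqref{PI} passes to limits.
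\end{lem}

\begin{proof}
Let $K_i$ be the field generated by the derivatives of order at most $i$. For large $i$, the extension $K_{i+1}/K_i$ is algebraic. Differentiating minimal polynomials gives $DK_{i+1}\subset K_{i+1}$, so $K_f=K_{i+1}$.

Coordinates adapted to a limit $g$ are adapted to $f$, and in these coordinates $I_f\subset I_g$. Hence the transcendence degree can only decrease, and it stays the same exactly when $I_g=I_f$. In that case $f$ and $g$ have the same Zariski closure, and therefore the same adapted coordinates. A limit of a limit is a limit, so a limit of least transcendence degree is minimal. The last assertion is clear.
\end{proof}

For the rest of Sections 2 and 3, the curve $f$ is as in Theorem \ref{A}.

\begin{defn}
An expression $P=X_0^a(x')^mp$, with $p\in\mathcal R\setminus I_f$, is \emph{admissible of weight $m$} if it is a polynomial in the $X_i$ and their derivatives with respect to $z$.
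\end{defn}

For a given $p\notin I_f$, this holds once $m$, and then $a$, are large. An admissible $P$ defines a holomorphic section $P(f)$ of $f^\star\mathcal O(a)$, and $P(g)\not\equiv0$ for every limit $g$. Products of admissible expressions are admissible. The function $x'$ and each element of $K_f^\times$ are quotients of two admissible expressions with the same $a$. It follows that a divisor is moderate exactly when its absolute value is bounded by some $\dv P(f)$.

\medskip
Following the rescaling method of Brody and Zalcman \cite{Brody,Zal}, we set
$$\rho(z)=\min_{w\in\C}\Big(|z-w|+\frac1{|f'(w)|}\Big).$$
This function is positive and $1$-Lipschitz, and $|f'|\le1/\rho$. Unless we say otherwise, distances $d$, lengths $\ell$, areas $A$ and balls $B(z,r)$ refer to the complete metric $|dz|/\rho$.

The function $\log\rho$ is $1$-Lipschitz for $d$. So the areas of the balls of any fixed radius lie between two positive constants. We put
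$$\Delta_z=\{w:|w-z|\le\rho(z)/2\}\subset B(z,1),\qquad f_z(\zeta)=f(z+\rho(z)\zeta).$$
The maps $f_z$ form a normal family on the unit disc $\D$.

Let $N\ge4$. We call $z$ \emph{$N$-central} if $\rho(w)\ge\rho(z)/2$ whenever $|w-z|\le N\rho(z)$. In that case $|f_z'|\le2$ for $|\zeta|\le N$, and $|f_z'|\ge1$ at some point of $\overline\D$. Thus if $z_N$ is $N$-central and $N\to\infty$, a subsequence of $f_{z_N}$ converges to a limit of $f$.

From a point which is not central we can move by at most $N\rho$ and divide $\rho$ by more than two. This process must stop, since $\rho$ is continuous and positive. Therefore
\begin{equation}\label{near}
\text{for every $z$ there is an $N$-central point $w$ with }|w-z|\le2N\rho(z).
\end{equation}
The \emph{depth} $\tau(z)$ is the distance from $z$ to the closed set of $N$-central points. Constants may depend on $N$.

\begin{lem}\label{three}
Let $P$ be admissible of weight $m$. Put $\psi=\log(\rho^m|P(f)|)$, and let $\nu$ be the counting measure of $\dv P(f)$. Then $\psi$ is bounded above. If $N$ is large enough, then
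$$\nu(\Delta_z)+\int_{\Delta_z}\psi^2\,dA\le Ce^{C\tau(z)}\qquad(z\in\C).$$
\end{lem}

\begin{proof}
By normality, on $|\zeta|<9/10$ the sections $P(f_z)$ are uniformly bounded holomorphic functions, in frames of norm comparable to $1$. Hence $\psi$ is bounded above. Set $H(z)=1+\sup\psi-\max_{\Delta_z}\psi$. The Poisson--Jensen formula bounds the left side of the assertion by $CH(z)^2$. The three circles theorem gives $H(w)\le CH(z)$ if $|w-z|\le\rho(z)/10$.

It remains to bound $H$ at the $N$-central points. If this failed for every $N$, we would obtain a limit $g$ with $P(g)\equiv0$, contrary to minimality.
\end{proof}

Let $\Omega=\{\tau>1\}$. Its complement contains a disc, so each component of $\Omega$ has a Poincar\'e metric $\sigma|dz|$ of curvature $-1$. The next lemma is a form of uniform perfectness, in the sense of \cite{BP}.

\begin{lem}\label{compare}
We have $\sigma\ge c/\rho$ on $\Omega$, and $\sigma\le4/\rho$ on $\{\tau\ge2\}$.
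\end{lem}

\begin{proof}
The second bound holds because $\Delta_z\subset\Omega$ when $\tau(z)\ge2$.

For the first, we claim that there is $M$ such that no annulus $\{r\le|z-w|\le Mr\}$, with $w$ central and $r\ge\rho(w)/2$, lies in $\Omega$. Suppose that such an annulus lies in $\Omega$, with $M\ge4$. By \eqref{near}, we have $\rho\ge Mr/8N$ on the circle $|z-w|=Mr/2$. The image of this circle under $f$ then has length at most $8\pi N$. By \eqref{PI}, the map $\zeta\mapsto f(w+Mr\zeta/2)$ has bounded area on $\D$. Its derivative is at least $M/4$ at some point with $|\zeta|\le4/M$.

If $M$ could tend to infinity, Zalcman's lemma would give a limit of $f$ of finite area, hence contained in a rational curve. But all limits of $f$ have the same Zariski closure as $f$. This proves the claim.

Given $z\in\Omega$, take $w$ as in \eqref{near} and put $r=|z-w|$. By the claim there is $w'\notin\Omega$ with $r\le|w'-w|\le Mr$. Comparison with $\C\setminus\{w,w'\}$ gives $\sigma(z)\ge c/Mr$, and $r\le2N\rho(z)$.
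\end{proof}

\begin{lem}\label{iso}
The following assertions hold.
\begin{enumerate}
\item[(a)] For every compactly supported Lipschitz function $\phi\ge0$,
$$\int\phi\,dA\le C\int|d\phi|\,dA+C\int_{\{\tau\le4\}}\phi\,dA.$$
Moreover $A(B(z,r))\ge ce^{cr}$ for $1\le r\le\tau(z)-2$.
\item[(b)] Every Jordan domain $U$ as in \eqref{PI} satisfies $A(U)\le C(1+\ell(\partial U))^k$.
\item[(c)] For every $\lambda<1/4$ there is $t_0\ge3$ such that the first Dirichlet eigenvalue of every smooth open set $U\Subset\{\tau>t_0\}$, for the Poincar\'e metric of $\Omega$, exceeds $\lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U\Subset\Omega$ be a smooth domain. Let $n(U)$ be the number of its boundary curves which enclose a point of $\C\setminus\Omega$. We have the classical inequality
\begin{equation}\label{GB}
A_\sigma(U)\le\ell_\sigma(\partial U)+2\pi n(U).
\end{equation}
To see it, first fill in the holes of $U$ that lie in $\Omega$. Then $\pi_1(U)$ injects into $\pi_1(\Omega)$, and $U$ lifts to the corresponding covering. The convex core of that covering has area at most $2\pi n(U)$. If $r$ is the distance to the core, then outside the core the field $\tanh(r)\,\partial_r$ has norm at most $1$ and divergence $1$. In the simply connected case we use $\tanh(r/2)\,\partial_r$, where $r$ is the distance to a point. The divergence theorem gives \eqref{GB}.

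Each curve counted by $n(U)$ encloses a central point $w$, together with $\Delta_w$. On that curve $\rho(z)\le3|z-w|$, so its length is at least $2\pi/3$. By \eqref{GB} and Lemma \ref{compare}, a linear isoperimetric inequality holds in $\{\tau>2\}$. Apply it to the level sets of $\phi\min(1,(\tau-3)^+)$ and of the distance to $z$, and use the coarea formula. This gives (a).

For (b), take a maximal $9$-separated set of central points at distance at most $4$ from $U$. If it has $n$ elements, then (a) gives $A(U)\le C(\ell(\partial U)+n)$. At most $C(1+\ell(\partial U))$ of these points are within distance $4$ of $\partial U$. For each other point $w$, the disc $|z-w|<2\rho(w)$ lies in $U$, and $f$ has area at least $c$ on it. These discs are disjoint, so (b) follows from \eqref{PI}.

Finally, let $U\Subset\{\tau>t\}$. Each curve counted by $n(U)$ now encloses a ball of radius $t$, which has area at least $ct$. By (b), the length of such a curve tends to infinity with $t$. Hence \eqref{GB} gives $A_\sigma(U)\le(1+\varepsilon_t)\ell_\sigma(\partial U)$, with $\varepsilon_t\to0$. Cheeger's inequality \cite{Che} bounds the first eigenvalue below by $\frac14(1+\varepsilon_t)^{-2}$.
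\end{proof}

\section{Proof of Theorem \ref{A}}

\noindent\textbf{Step 1.} We first find large balls of polynomial area, by a subdivision argument in the style of \cite{Gro}. We claim that there are simple closed polygons of arbitrarily large length $\ell$ whose interior contains a ball of radius $\sqrt\ell$.

Suppose not. Let $\Phi(\ell)$ be the supremum of the ratio of enclosed area to length, over simple closed polygons of length at most $\ell$. It is finite, by Lemma \ref{iso}(b) and, for short polygons, by comparison with the Euclidean metric.

Take a simple closed polygon of large length $\ell$ and cut it into three arcs of equal length. The closed $\sqrt\ell$-neighbourhoods of the arcs cover the enclosed disc. By Sperner's lemma they have a common point. Join that point to each arc by a polygonal path of length at most $2\sqrt\ell$. This writes the polygon as a sum of three loops, each of length at most $3\ell/4$, and of total length at most $\ell+12\sqrt\ell$.

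Decompose these loops into simple polygons. By additivity of winding numbers, their interiors cover the original interior up to a null set. Therefore
$$\Phi(\ell)\le(1+C\ell^{-1/2})\,\Phi(3\ell/4)$$
for large $\ell$, and so $\Phi$ is bounded. Let $a(r)$ be the area of $\{|z|<r\}$. The Cauchy--Schwarz inequality now gives $a(r)^2\le Cr\,a'(r)$. This is impossible, because $\int^\infty dr/r$ diverges. The claim follows.

By Lemma \ref{iso}(b), the balls just found have area at most $C\ell^k$. Consider the radii $8^i$ between $\ell^{1/4}$ and $\ell^{1/2}$, and apply the pigeonhole principle. We obtain centres $z_j$ and radii $R=R_j\to\infty$ such that, with $B_r=B(z_j,r)$ and $V=V_j=A(B_R)$,
\begin{equation}\label{fat}
A(B_{8R})\le CV\le R^C.
\end{equation}
Let $\chi=\chi_j$ be the $1/R$-Lipschitz function $\min\big(1,(2-d(z_j,\cdot)/R)^+\big)$. These choices are fixed from now on, and they will serve for every $N$.

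Lemma \ref{iso}(a) has two consequences. The first is
\begin{equation}\label{depth}
\tau\le C\log R\quad\text{on }B_{7R}.
\end{equation}
The second is $\int_{\{\tau\le4\}}\chi\,dA\ge cV$. Hence, if a set $\mathcal E\subset\C$ comes within a bounded distance of every $N$-central point, then
\begin{equation}\label{many}
\sum_{z\in\mathcal E}\chi(z)\ge cV\quad\text{for large }j.
\end{equation}

\medskip
\noindent\textbf{Step 2.} Fix an admissible $P$. Take $\psi,\nu,N$ as in Lemma \ref{three}, and put $\mu=\nu+dA$. Let $u$ be a difference of subharmonic functions on $\C$, and let $b=\rho|\nabla u|$ be the norm of $du$. We say that $u$ is \emph{controlled by $P$} if
$$|\Delta u|\le C\mu\quad\text{as measures},\qquad b\le Ce^{-\psi}.$$

By the Cauchy estimates, $\log|P(f)|$ is controlled by $P$. If $W$ is as in (ii), then $\log|W|$ is controlled by a suitable $P$. Indeed, $W'/W$ is zero or a quotient of admissible expressions of weights $m+1$ and $m$. We take for $P$ the denominator, multiplied by an admissible expression whose divisor dominates $|\dv W|$.

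The main part of the proof is to show that every controlled function satisfies
\begin{equation}\label{goal}
\int_{B_{2R}}b\,dA\le CR^{1/4}V.
\end{equation}

We begin with local estimates. In the coordinate $\zeta$ at $z$, on $|\zeta|<3/4$, the function $\partial u/\partial\zeta$ is the sum of a holomorphic function $g$ and a Cauchy transform. The $L^1$ norm of the latter is at most $C\mu(B)$, where $B=B(z,2)$. The functions $|g|^p$ and $\log(1+|g|/\Lambda)$ are subharmonic. So for $0<p<1$ and $\Lambda\ge1$,
\begin{align}
\int_{\Delta_z}b\,dA&\le C\mu(B)+C\Big(\int_Bb^p\,dA\Big)^{1/p},\label{loc1}\\
\int_{\Delta_z}b\,dA&\le C\mu(B)+C\Lambda\exp\Big(C\int_B\log(1+b/\Lambda)\,dA+C\mu(B)/\Lambda\Big).\label{loc2}
\end{align}
Take $\Lambda=1$ and use Lemma \ref{three}. We find that
\begin{equation}\label{shallow}
\int_{\Delta_z}b\,dA\ \text{ is bounded on every set where $\tau$ is bounded.}
\end{equation}
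Lemma \ref{three}, \eqref{fat} and \eqref{depth} also give a constant $a$ such that
\begin{equation}\label{apriori}
\mu(B_{7R})+\int_{B_{7R}}\log^2(1+b)\,dA\le R^a.
\end{equation}
We now fix numbers $0<q<s<1/2$ with $a\big(\frac1{2q}-1\big)\le\frac14$.

\medskip
\noindent\textbf{Step 3.} Let $M$ be the operator on $\Omega$ which averages a function over hyperbolic circles of radius $T$, taken in the universal covering. It is symmetric for the Poincar\'e area, and its $L^2$ norm is at most $1$. It multiplies each solution of $\Delta_\sigma\phi=-s(1-s)\phi$ by the number
$$\varphi=\frac1{2\pi}\int_0^{2\pi}(\cosh T-\sinh T\cos\theta)^{-s}\,d\theta\le C_se^{-sT}.$$
Choose $T$ so that $\varphi\le\frac12e^{-qT}$.

By Lemma \ref{compare} there is $T'\ge 1$ such that the hyperbolic ball of centre $z$ and radius $T+1$ always lies in $B(z,T')$. Take $t_0$ from Lemma \ref{iso}(c) for $\lambda=s(1-s)$, and put $G=\{\tau>t_0+T'\}$. We claim that
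\begin{equation}\label{norm}
\|1_GM1_G\|_{L^2\to L^2}\le\varphi .
\end{equation}

Let $G_0\subset G$ be compact, and let $U\Subset\{\tau>t_0\}$ be a smooth open set containing its $T'$-neighbourhood. Since $s(1-s)$ is below the Dirichlet spectrum of $U$, there is a positive solution $\phi$ on $U$. For $w$ supported in $G_0$ we have, on $G_0$,
$$|Mw|^2\le M\phi\cdot M(w^2/\phi)=\varphi\,\phi\,M(w^2/\phi).$$
Integrating and using the symmetry of $M$ gives \eqref{norm}. This is Schur's test.

\medskip
\noindent\textbf{Step 4.} Let $\beta=|\nabla u|/\sigma$, which is comparable to $b$ on $\{\tau\ge2\}$. Take $z\in G$, and let $\pi:\D\to\Omega$ be the universal covering of its component, with $\pi(0)=z$. The function $\vartheta=\partial(u\circ\pi)/\partial\zeta$ satisfies
$$\beta\circ\pi=(1-|\zeta|^2)|\vartheta|.$$
Hence $|\vartheta|\le e^T\beta\circ\pi$ on the hyperbolic circle of radius $T$.

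On the hyperbolic disc of radius $T+1$, write $\vartheta=g+\gamma$. Here $\gamma$ is the Cauchy transform of the restriction of $\bar\partial\vartheta$ to this disc, and $g$ is holomorphic. The multiplicity of $\pi$ on the disc is bounded, because Lemma \ref{compare} bounds the injectivity radius from below. Consequently $|\gamma|\le S_0\circ\pi$, where
$$S_0(w)=C\int_{B(w,2T')}\frac{d\mu(w')}{d(w,w')}.$$
Put $S=S_0+e^T\beta\,1_{\{t_0<\tau\le t_0+T'\}}$. By Fubini's theorem and \eqref{shallow},
\begin{equation}\label{source}
\int_{B_r}S\,dA\le C\mu(B_{r+2T'}).
\end{equation}

Let $\Psi(t)$ be either $t^q$ or $\log(1+t/\Lambda)$. It is increasing and subadditive, and $\Psi(|g|)$ is subharmonic. So almost everywhere on $G$,
$$\Psi(\beta)\le M\big(1_G\Psi(e^T\beta)\big)+\Psi(S)+2M\Psi(S).$$
Write $\|\cdot\|_r$ for the $L^2$ norm on $G\cap B_r$ with respect to the Poincar\'e area. By \eqref{norm},
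\begin{equation}\label{contract}
\|\Psi(\beta)\|_r\le\tfrac12e^{-qT}\|\Psi(e^T\beta)\|_{r+T'}+C\Big(\int_{B_{r+T'}}\Psi(S)^2\,dA\Big)^{1/2}.
\end{equation}

\medskip
\noindent\textbf{Step 5.} We use \eqref{contract} twice. First take
$$\Psi_i(t)=\log(1+t/\Lambda_i),\qquad\Lambda_i=e^{iT}R^a.$$
Then $\Psi_{i+1}(e^Tt)=\Psi_i(t)$ and $\Psi_i(t)^2\le t/R^a$. By \eqref{apriori} and \eqref{source},
$$\|\Psi_{i+1}(\beta)\|_r\le\tfrac12\|\Psi_i(\beta)\|_{r+T'}+C\qquad(r\le7R-3T').$$
We also have $\|\Psi_0(\beta)\|_{7R}^2\le CR^a$. After $i=O(\log R)$ iterations we get $\|\Psi_i(\beta)\|_{6R}\le C$, and $\Lambda_i$ is bounded by a power of $R$. Now \eqref{loc2} with $\Lambda=\Lambda_i$, together with \eqref{shallow}, yields
\begin{equation}\label{poly}
\int_{B_{5R}}b\,dA\le R^C.
\end{equation}

Next take $\Psi(t)=t^q$. Since $S^{2q}\le1+S$, we obtain
$$\|\beta^q\|_r\le\tfrac12\|\beta^q\|_{r+T'}+C\mu(B_{r+3T'})^{1/2}.$$
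Iterate this $\lfloor\sqrt R/2T'\rfloor$ times. The remainder tends to zero by \eqref{poly}. Using \eqref{shallow} outside $G$, we find
$$\int_{B_r}b^{2q}\,dA\le C\mu(B_{r+\sqrt R})\qquad(R\le r\le4R+2).$$
Finally, sum \eqref{loc1}, with $p=2q$, over a covering of $B_r$ of bounded multiplicity. By \eqref{apriori} and the choice of $q$,
\begin{equation}\label{L1}
\int_{B_r}b\,dA\le C\mu(B_{r+2\sqrt R})^{1/2q}\le CR^{1/4}\mu(B_{r+2\sqrt R})\qquad(R\le r\le4R).
\end{equation}

\medskip
\noindent\textbf{Step 6.} For $u=\log|P(f)|$ we have $\Delta u\ge2\pi\nu-C\,dA$. Integrate this against an $R^{-1/2}$-Lipschitz cut-off function which equals $1$ on $B_r$ and vanishes outside $B_{r+\sqrt R}$. By \eqref{L1},
$$\mu(B_r)\le CV+CR^{-1/4}\mu(B_{r+3\sqrt R})\qquad(3R\le r\le4R-\sqrt R).$$
Iterating $\lfloor\sqrt R/4\rfloor$ times and using \eqref{apriori}, we get
\begin{equation}\label{zeros}
\mu(B_{3R})\le CV.
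\end{equation}
Together with \eqref{L1}, this proves \eqref{goal} for every function $u$ controlled by $P$. Green's formula then gives
$$\Big|\int\chi\,\Delta u\Big|\le\frac1R\int_{B_{2R}}b\,dA\le CR^{-3/4}V.$$

This proves (ii). It also proves that $\langle\dv dh\rangle_j\to0$, because $\log|h'|$ is a difference of two functions of the form $\log|P(f)|$. The upper bound in (i) follows from \eqref{zeros}.

For the lower bound, apply Lemma \ref{three} to the product of the numerators and denominators of $h$ and $h'$. Consider the compact closure of the family of maps $f_z|_\D$ with $z$ central. Along each map in this closure, $h$ is a non-constant meromorphic function. By Hurwitz's theorem there are finitely many constants $c_i$ such that, for each central $z$, some $h-c_i$ vanishes in $\Delta_z$. By \eqref{many}, the zeros of the functions $h-c_i$ have total average at least $c>0$. By (ii), the zeros of each $h-c_i$ have asymptotically the same average as the poles of $h$. This proves Theorem \ref{A}.\qed

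\section{Proof of Theorem \ref{B}}

We replace $f$ by the given minimal limit. If $Y$ is a curve, its genus is at most one and the theorem is clear. Otherwise Theorem \ref{A} applies to $f$ and to all its limits.

Let $Z$ be a smooth projective model of $K=K_f$ which dominates $Y$, and put $\dim Z=n+1$. Suppose that $\kappa(L)>0$. After taking a power and pulling back, we have a non-zero tensor $\eta$ and a function $h\in K\setminus\C$ such that
$$\eta,\ h\eta\in H^0(Z,\otimes^mT_Z^\star).$$
On a limit of $f$ we shall construct an entire function which vanishes at the poles of $h$ and contradicts Theorem \ref{A}.

\subsection{Wronskians and their exponents}

Let $\mathcal N\subset\Omega_{K/\C}$ be the space of forms annihilated by $D$. The Lie derivative $\nabla$ along $D$ preserves $\mathcal N$; this is Bott's connection. Contract $\eta$ with $D$ in a maximal set of slots for which the result $\eta_0$ is non-zero. If this set has $e_0$ elements, then $\eta_0\in\otimes^{m-e_0}\mathcal N$, by maximality.

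Let $r$ be the dimension of the $K$-space spanned by the $\nabla^i\eta_0$. Then
$$\Sigma=\eta_0\wedge\nabla\eta_0\wedge\dots\wedge\nabla^{r-1}\eta_0\ne0,\qquad\nabla\Sigma=\Theta\,\Sigma$$
for some $\Theta\in K$. We put $e=e_0r+r(r-1)/2$.

\begin{defn}
Let $v\in K\setminus\C$. A \emph{free arc} for $v$ consists of a finitely generated field $\F/\C$ and a $\C$-embedding $K\to\F((t))$ with three properties. It commutes with $d/dv$. It sends $v$ to $t^p$ for some $p\ge1$. It induces an isomorphism
\begin{equation}\label{free}
\Omega_{K/\C}\otimes_K\F((t))\simeq\Big(\Omega_{\F/\C}\oplus\F\,\frac{dt}t\Big)((t)).
\end{equation}
\end{defn}

Geometrically, this is a family of formal leaves with the largest possible number of parameters. We write $\ord^-$ for the order of a pole.

\begin{lem}\label{exponent}
For each $v$ there is a constant $C_v\ge0$ with the following property. On every free arc for $v$, the form $\Theta\,dx$ has at most a simple pole, its residue is an integer, and
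$$r\ord^-h-e\ord dx\le\res(\Theta\,dx)\le C_v\ord v.$$
\end{lem}

\begin{proof}
Write $\dot x=dx/dt$. Under \eqref{free}, the space $\mathcal N$ spans $\Omega_{\F/\C}((t))$, and $\dot x\nabla$ becomes $d/dt$. Since $Z$ is proper, the arc extends to a morphism $\operatorname{Spec}\F[[t]]\to Z$. So the tensors $\dot x^{e_0}\eta_0$ and $h\dot x^{e_0}\eta_0$ have no pole in $t$. Neither have their Wronskians with respect to $t$, which are $\dot x^e\Sigma$ and $h^r\dot x^e\Sigma$. A non-zero coordinate $w\in\F((t))$ of $\Sigma$ satisfies $dw/w=\Theta\,dx$. This proves everything except the upper bound.

Let $\delta=v\,d/dv$ and $\lambda=\Theta\,\delta x\in K$. On the arc,
$$\lambda=\res(\Theta\,dx)/p+O(t).$$
We show that only finitely many constant terms occur as the free arc varies.

Fix generators $y_1=\lambda,y_2,\dots,y_l$ of $K$. After replacing some of $y_2,\dots,y_l$ by their inverses, we may assume that they all lie in $\F[[t]]$. There are finitely many such replacements, so it suffices to treat each one. The functions $\delta^iy_a$, for $0\le i\le n+1$, are the coordinates of an affine model $Z^*$ of $K$, which does not depend on the arc. The centre $c\in Z^*(\F)$ of the arc lies in the closed subset
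$$Z^*_0=\{\delta^iy_a=0\text{ for all $a$ and all }1\le i\le n+1\}.$$

On the right side of \eqref{free}, let $\delta$ multiply the coefficient of $t^j$ by $j/p$. Then $\delta$ commutes with $d$. The forms $d\delta^iy_a$, for all $i\ge0$, span an $\F[[t]]$-lattice $\mathcal M$ of rank $n+1$ which is stable under $\delta$. By the Cayley--Hamilton theorem on $\mathcal M/t\mathcal M$ and Nakayama's lemma, the forms with $i\le n$ already span it. This is the saturation lemma of G\'erard and Levelt \cite{GL}.

A lattice stable under $\delta$ contains the homogeneous components of its elements, and it is $t$-adically closed. The form $d\lambda$ has no component of degree zero, because the constant term of $\lambda$ is a rational number. Therefore $d\lambda=\delta\xi$ for some $\xi=\sum_{a}\sum_{i\le n}g_{ia}\,d\delta^iy_a$ with $g_{ia}\in\F[[t]]$. Since $t$ divides $\delta g_{ia}$, we obtain
\begin{equation}\label{crit}
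d\lambda\equiv\sum_a\sum_{i\le n}g_{ia}\,d\delta^{i+1}y_a\pmod{t\mathcal M}.
\end{equation}

The dual of $\mathcal M/t\mathcal M$ is the limit at $c$ of the tangent spaces of $Z^*$ along the arc. By Whitney's theorem \cite{Whi}, the variety $Z^*$ has a finite stratification by smooth algebraic strata such that $Z_0^*$ is a union of strata and condition (a) holds. This condition says that any limit of tangent spaces of $Z^*$ at a point of a stratum $S$ contains the tangent space of $S$. It is an algebraic condition on the Nash blow-up, so it also holds at $\F$-points.

Let $S\subset Z_0^*$ be the stratum containing $c$. The right side of \eqref{crit} vanishes on $T_cS$. Hence $c$ is a critical point of $\lambda|_S$. A regular function on a smooth complex algebraic variety has finitely many critical values, and the lemma follows.
\end{proof}

\subsection{Exceptional points}

Choose a non-empty affine open set $Z^\circ\subset Z$ on which $x$, $h$ and $\Theta$ are regular. Let $\mathcal V$ be the finite set of inverses of non-constant generators of its coordinate ring. Each point of $\C$ which the lift of $f$ maps outside $Z^\circ$ is a zero of some $v\in\mathcal V$. Fix an admissible $P$ with
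$$\dv P(f)\ge e\,|\dv dx|+\sum_{v\in\mathcal V}C_v|\dv v|.$$

Consider the function
$$W=(x')^e\exp\int\Theta\,dx,$$
which is a priori multivalued. We call $z\in\C$ \emph{tame} if $W$, $h^rW$ and $P(f)/W$ are single-valued and holomorphic near $z$. Points mapped to $Z^\circ$ are tame. So are the zeros of $v\in\mathcal V$ at which the conclusions of Lemma \ref{exponent} hold.

Fix a non-principal ultrafilter on the indices $j$. The \emph{density} of a set $\mathcal E\subset\C$ is the limit of $V_j^{-1}\sum_{z\in\mathcal E}\chi_j(z)$ along it. Density is finitely additive. By Theorem \ref{A}, for $g\in K^\times$ the points with $\ord_zg\ge M$ have density $O(1/M)$.

The following lemma is a transcendence argument of Schneider--Lang type, in the spirit of McQuillan's refined tautological inequality \cite{McQ}.

\begin{lem}\label{density}
The points which are not tame have density zero.
\end{lem}

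\begin{proof}
Suppose not. Then some $v\in\mathcal V$ has a set $\mathcal E$ of non-tame zeros of positive density. We shall shrink $\mathcal E$ several times, keeping its density positive. We may assume that $\ord v=p$ is constant on $\mathcal E$, and that fixed generators $y_1,\dots,y_l$ of $K$ are holomorphic at its points. At each point of $\mathcal E$ we choose a local coordinate $t$ with $v=t^p$.

\smallskip
\emph{A recursion.} Let $y=\sum c_it^i$ be one of the generators, and let $\delta=v\,d/dv$. Choose a polynomial relation $Q(v,y,\delta y,\dots,\delta^ky)=0$ of least order and then of least degree. The partial derivatives $Q_i$ with respect to the $\delta^iy$ are not all zero in $K$. We may assume that the minimum $o$ of their orders is constant on $\mathcal E$.

Let $\alpha(j)$ be the coefficient of $t^o$ in $\sum_iQ_i\cdot(j/p)^i$. It is a non-zero polynomial in $j$, whose coefficients are polynomials in $c_0,\dots,c_o$. For $j_0>o$, expand $Q$ at $\sum_{i\le j_0}c_it^i$ and take the coefficient of $t^{j_0+o+j}$. This gives Hurwitz's recursion \cite{Hur}:
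\begin{equation}\label{rec}
\alpha(j_0+j)\,c_{j_0+j}=\sum_{i_1+\dots+i_s\le j-1}\gamma_{j,i_1,\dots,i_s}\,c_{j_0+i_1}\cdots c_{j_0+i_s}\qquad(j\ge1).
\end{equation}
Here $s\ge0$ and the indices $i_1,\dots,i_s$ are positive. The coefficients $\gamma$ are polynomials of bounded degree in $c_0,\dots,c_{j_0}$, and they do not depend on the point of $\mathcal E$.

\smallskip
\emph{A generic arc.} Attach to each point of $\mathcal E$ the vector of the coefficients $c_0,\dots,c_o$ of all the generators. Choose a minimal Zariski closed set $B_0$ containing these vectors for a subset of positive density, and shrink $\mathcal E$ to that subset. Then $B_0$ is irreducible, and its proper closed subsets account for density zero.

Choose $j_0$ larger than all the numbers $o$ and all the integer roots of the polynomials $\alpha$, viewed over $\C(B_0)$. Repeat the construction with the coefficients $c_0,\dots,c_{j_0}$. We obtain an irreducible variety $B$ which dominates $B_0$.

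Put $\F=\C(B)$. The recursions \eqref{rec} define series $y_a\in\F[[t]]$. Each fixed truncation of these series specialises to the actual expansions at the points of $\mathcal E$, outside a set of density zero. So the series satisfy the algebraic and differential relations which hold in $K$. A non-zero element of $\C[v,y_1,\dots,y_l]\subset K$ gives a non-zero series. Otherwise it would vanish to arbitrarily high order on sets of a fixed positive density. We thus have an embedding $K\to\F((t))$ which commutes with $d/dv$.

\smallskip
\emph{The dimension of $B$.} We claim that $\dim B\ge n$. Set
$$\Pi_j=\prod_\alpha\prod_{i=1}^j\alpha(j_0+i)^{\lfloor j/i\rfloor},$$
where $\alpha$ runs over the polynomials attached to the generators. If $i_1+\dots+i_s\le j-1$, then $\alpha(j_0+j)\Pi_{i_1}\cdots\Pi_{i_s}$ divides $\Pi_j$. Let $F$ be a polynomial of degree at most $d$ in $v,y_1,\dots,y_l$. By induction on \eqref{rec}, the coefficient of $t^j$ in $F$, multiplied by $\Pi_j$, is a polynomial function on $B$ of degree $O(d+j\log(j+1))$.

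Suppose that $\dim B\le n-1$. Then the requirement $\ord_tF\ge d\log d$ amounts to $O(d^n\log^{2n}d)$ linear conditions over $\C$. The polynomials of degree at most $d$ span a subspace of $K$ of dimension at least $cd^{n+1}$. So for large $d$ some non-zero $F\in K$ meets the requirement. Along the ultrafilter, the average of its zeros is then at least $c\,d\log d$, while the average of its poles is at most $Cd$. This contradicts Theorem \ref{A}(ii) and proves the claim.

\smallskip
Each $\C$-derivation of $\F$, applied to the coefficients of the series, gives a horizontal section of the dual of $\Omega_{K/\C(v)}\otimes_K\F((t))$. This connection has rank $n$. A non-zero derivation gives a non-zero section, since the coefficients generate $\F$. Horizontal sections which are independent over $\F$ are independent over $\F((t))$. Hence $\dim B=n$, and \eqref{free} is an isomorphism.

The arc is therefore free, and Lemma \ref{exponent} applies to it. The conclusions of that lemma involve finitely many coefficients. They hold at all points of $\mathcal E$ outside a set of density zero, so these points are tame. This is a contradiction.
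\end{proof}

\subsection{End of the proof}

For each $N$ there is an $N$-central point $z_N$ such that every $w$ with $|w-z_N|\le N\rho(z_N)$ is tame. Otherwise the non-tame points would come within distance $2N$ of every central point, and \eqref{many} would contradict Lemma \ref{density}.

A subsequence of $f_{z_N}$ converges to a limit $g$. By Lemma \ref{minimal} we may identify $K_g$ with $K$. Let $W_N$ be the function $W$ attached to $f_{z_N}$. It is single-valued and holomorphic on $|\zeta|<N$.

Take any circle on which the numerators and denominators of $x'$, $h$ and $\Theta$ do not vanish along $g$, omitting $\Theta$ if it is zero. Normalise $W_N$ to equal $1$ at a point of this circle. Then $W_N$, $h^rW_N$ and $P(f_{z_N})/W_N$ converge uniformly near the circle, and hence inside it. Therefore every point is tame for $g$.

Along $g$ we have thus obtained an entire function $W\not\equiv0$ with
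$$r\ord_z^-h\le\ord_zW\le\ord_zP(g)\qquad(z\in\C).$$
Apply Theorem \ref{A} to $g$. The function $W/(x')^e$ has a moderate divisor, and its logarithmic differential is $\Theta\,dx$. Since $\langle\dv dx\rangle_j\to0$, part (ii) gives $\langle\dv W\rangle_j\to0$. But $\dv W$ dominates the polar divisor of $h$, whose average is bounded below by part (i). This contradiction shows that $\kappa(L)\le0$.

The bundles $\Omega^p_Y$ embed in tensor powers of $T_Y^\star$. Hence $\kappa(Y)\le0$, and no line bundle in $\Omega_Y^p$, with $p\ge1$, has Kodaira dimension $p$. By \cite{Cam}, the latter property means that $Y$ is special.\qed

\begin{proof}[Proof of Corollary \ref{cor}]
By the filling theorem \cite{Bri}, the Dehn function of $\pi_1(X)$ is equivalent to the filling area function of $X$. So every contractible Lipschitz loop of length $\ell$ bounds a Lipschitz disc of area at most $C(1+\ell)^k$. Since $\pi_2(X)=0$, the Fubini--Study form has the same integral over any two discs with the same boundary. Over a holomorphic disc this integral is the area. Thus every entire curve in $X$ satisfies \eqref{PI}. If one of them were differentially algebraic, Theorem \ref{B} would give a positive-dimensional subvariety which is not of general type.
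\end{proof}

\section{Further remarks}

Theorem \ref{B} can be read as a dichotomy for an arbitrary projective variety $X$. Either $X$ has a positive-dimensional subvariety of Kodaira dimension at most zero, or every differentially algebraic entire curve in $X$ violates \eqref{PI} for all $C$ and $k$. In Corollary \ref{cor}, it is enough that some K\"ahler class vanish on $\pi_2(X)$, and the proof is the same.

\smallskip
The hypothesis \eqref{PI} cannot be dropped from Theorem \ref{A}. The curve $[1:e^z:e^{\sqrt2z}]$ in $\PP^2$ is minimal, but the function $e^z\in K_f$ has no poles. This example does not contradict the conclusion of Theorem \ref{B}.

\smallskip
By Demailly's theorem \cite{Dem}, all entire curves in a manifold of general type satisfy a non-trivial algebraic differential equation. In dimension at least three, the resulting system may be underdetermined, so $K_f$ may have infinite transcendence degree. Sections 2 and 3 use finiteness of this degree only to ensure that all limits of $f$ satisfy the same equations. Section 4 uses it in an essential way. In particular, we have no analogue of Lemma \ref{exponent} for foliations of higher rank.

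\end{document}
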